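\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,mathrsfs,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\Delta^{\rm HK}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\BA}{\mathscr{S}}

\title{\large\bf Burkholder's constant for Riesz and Beurling--Ahlfors transforms on tamed Dirichlet spaces, and the conjectures of Iwaniec and Iwaniec--Martin}
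\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Esaki, Xu and Kuwae \cite{EXK} proved $L^p$-bounds for the Riesz transform on Dirichlet spaces tamed by a measure-valued lower Ricci bound. Later, Ouyang, Spector and Stockdale \cite{OSS} derived a weak type estimate for Riesz transforms from an obstacle problem. We show that an obstacle problem in a Hilbert module yields Burkholder's inequality with no loss in the constant. On a tamed space this bounds the Riesz transform and the Beurling--Ahlfors transform of $1$-forms for $1<p<\infty$, and the covariant and second order Riesz transforms for $1<p\leq2$. The bound is $p^*-1$, where $p^*=\max\{p,p/(p-1)\}$, times an explicit factor which equals $1$ when the curvature is bounded below by a constant. In the flat case we prove Iwaniec's conjecture that the Beurling--Ahlfors transform has norm $p^*-1$, its extension to differential forms on $\R^n$ conjectured by Iwaniec and Martin, and the quasiconcavity of Burkholder's functional. The optimal Sobolev exponent for quasiregular mappings follows in all even dimensions.
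\end{abstract}

{\it Keywords}: Strongly local Dirichlet space, tamed space, Hilbert module, obstacle problem, Burkholder function, Riesz transform, Hodge--Kodaira Laplacian, Beurling--Ahlfors transform, quasiconvexity, quasiregular mapping.

\section{Statement of Main Theorems}

\subsection{Framework}
Let $(M,\m)$ be a $\sigma$-finite measure space. A \emph{Hilbert module} is a real $L^2$-normed $L^\infty(M;\m)$-module which is a Hilbert space (see \cite[Section~4.1]{EXK}). We write $\langle u,v\rangle$ and $|u|$ for its pointwise scalar product and norm, and set
\[
(u,v):=\int_M\langle u,v\rangle\,\d\m,\qquad \|u\|_p:=\||u|\|_{L^p(M;\m)}\in[0,+\infty].
\]
For the Euclidean results only the module $L^2(M;\R^N)$ is needed. Complex Hilbert spaces are regarded as real ones. For a bounded operator $R$ between Hilbert modules, $\|R\|_{p,p}$ is the least $C$ such that $\|Ru\|_p\leq C\|u\|_p$ whenever $\|u\|_p<\infty$.

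For $p\in]1,+\infty[$ put $p^*:=\max\{p,p/(p-1)\}$. For $\lambda>0$ and $x,y\geq0$ we use two functions of Burkholder \cite{Bu}:
\[
\Phi_\lambda(x,y):=\begin{cases}y^2-x^2,&x+y\leq\lambda,\\ \lambda^2-2\lambda x,&x+y\geq\lambda,\end{cases}
\qquad
{\sf B}_p(x,y):=\bigl(y-(p^*-1)x\bigr)(x+y)^{p-1}.
\]

\begin{defn}[Subordinate operator]\label{def:sub}
Let $\MM,\NN$ be Hilbert modules, $L$ a non-negative self-adjoint operator on $\MM$, and $T:D(L)\to\NN$ a linear map. We call $T$ \emph{subordinate to} $L$ if the following hold.
\begin{enumerate}
\item[(S1)] If $u\in\MM$ and $|u|\leq1$ $\m$-a.e., then $|e^{-tL}u|\leq1$ $\m$-a.e.\ for every $t>0$.
\item[(S2)] $\|Tu\|_2\leq\|Lu\|_2$ for every $u\in D(L)$.
\item[(S3)] $|Tu|\leq|Lu|$ $\m$-a.e.\ on the set $\{|u|=0\}$, for every $u\in D(L)$.
\end{enumerate}
\end{defn}

Condition (S3) holds in particular if $Tu$ vanishes a.e.\ where $u$ does, as is the case for differential operators on Sobolev spaces. The operator $L$ need not be local. Our basic result is the following.

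\begin{thm}\label{thm:main1}
Let $T$ be subordinate to $L$. Then for every $u\in D(L)$ and $\lambda>0$,
\begin{equation}\label{eq:main}
\int_M\Phi_\lambda(|Lu|,|Tu|)\,\d\m\leq0.
\end{equation}
Consequently $\lambda\,\m(|Lu|+|Tu|\geq\lambda)\leq2\|Lu\|_1$, and
\begin{equation}\label{eq:mainLp}
\|Tu\|_p\leq(p^*-1)\|Lu\|_p\qquad\text{for }p\in]1,2].
\end{equation}
\end{thm}

We now pass to the setting of \cite{EXK}. Let $M$ be a topological Lusin space, let $\m$ be a Borel measure with full support, and let $(\EE,D(\EE))$ be a quasi-regular symmetric strongly local Dirichlet form on $L^2(M;\m)$ with carr\'e du champ $\Gamma$. Its generator, semigroup and diffusion are denoted by $\Delta$, $(P_t)$ and ${\bf X}=(X_t,\mathbb P_x)$. The differential $\d:D(\EE)\to L^2(T^*\!M)$ takes values in the cotangent module and satisfies $|\d f|^2=\Gamma(f)$. Its adjoint is $\d_*$.

For a smooth measure $\nu$ with additive functional $A^\nu$, put $U_\beta\nu(x):=\E_x[\int_0^\infty e^{-\beta t}\d A^\nu_t]$. The Dynkin class $S_D({\bf X})$ consists of those $\nu$ for which $\|U_\beta\nu\|_\infty<\infty$ when $\beta>0$. The extended Kato class $S_{E\!K}({\bf X})$ and the Kato class $S_K({\bf X})$ are defined by requiring that $\lim_{\beta\to\infty}\|U_\beta\nu\|_\infty$ be less than $1$ and equal to $0$, respectively.

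\begin{assumption}\label{asmp}
The space is \emph{tamed} in the sense of \cite{ERST,EXK}. That is, ${\sf BE}_2(\kappa,\infty)$ holds for a signed smooth measure $\kappa$ with $\kappa^+\in S_D({\bf X})$ and $2\kappa^-\in S_{E\!K}({\bf X})$.
\end{assumption}

Here ${\sf BE}_2(\kappa,\infty)$ is the weak form of $\frac12\Delta\Gamma(f)-\Gamma(f,\Delta f)\geq\Gamma(f)\kappa$. We use it only through the known facts listed in Lemma~\ref{lem:calculus}. Under Assumption~\ref{asmp}, Braun \cite{Br} constructed the covariant derivative $\nabla$ and the non-positive Hodge--Kodaira Laplacian $\DD$ on $1$-forms, whose form domain is $H^{1,2}(T^*\!M)$. We identify $1$-forms with vector fields and give tensors the Hilbert--Schmidt norm. Let $\Pi$ be the orthogonal projection onto the closure of $\d(D(\EE))$. For $\alpha>0$, the \emph{Riesz transform} and the \emph{Beurling--Ahlfors transform} are
\[
\mathscr R_\alpha:=\d(\alpha-\Delta)^{-\frac12},\qquad \BA_\alpha:=(2\Pi-1)(-\DD)(\alpha-\DD)^{-1}.
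\]
Formally, $\BA_\alpha=(\d\d_*-\d_*\d)(\alpha-\DD)^{-1}$.

Choose $\alpha>\rho\geq0$ and $\nu\in S_D({\bf X})$ such that
\begin{equation}\label{eq:theta}
\kappa\geq-\rho\m-\nu,\qquad\theta:=\|U_{\alpha-\rho}\nu\|_\infty<1,
\end{equation}
and set
\[
C_{p,\theta}:=(p^*-1)(1-\theta)^{-|1-2/p|}.
\]
One can always take $\rho=0$, $\nu=\kappa^-$ and $\alpha$ large. If $\kappa^-\in S_K({\bf X})$, then $\theta\to0$ as $\alpha\to\infty$. If $\kappa\geq-\rho\m$, one takes $\nu=0$, so that $C_{p,\theta}=p^*-1$ for every $\alpha>\rho$.

\begin{thm}\label{thm:main2}
Without any curvature assumption,
\begin{equation}\label{eq:Riesz}
\|\d f\|_p\leq(p^*-1)\|(\alpha-\Delta)^{\frac12}f\|_p\qquad\text{for }p\in]1,2],\ \alpha\geq0,\ f\in D(\EE).
\end{equation}
Under Assumption~\ref{asmp} and \eqref{eq:theta}, the following hold.
\begin{enumerate}
\item[\rm(1)] $\|\mathscr R_\alpha\|_{p,p}\leq C_{p,\theta}$ for $p\in]1,+\infty[$.
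\item[\rm(2)] $\|\BA_\alpha\|_{p,p}\leq C_{p,\theta}$ for $p\in]1,+\infty[$.
\item[\rm(3)] $\|\nabla\omega\|_p\leq(1-\theta)^{-\frac12}C_{p,\theta}\|(\alpha-\DD)^{\frac12}\omega\|_p$ for $p\in]1,2]$ and $\omega\in H^{1,2}(T^*\!M)$.
\item[\rm(4)] $\|\nabla\d f\|_p\leq(1-\theta)^{-\frac12}(p^*-1)\|(\alpha-\Delta)f\|_p$ for $p\in]1,2]$ and $f\in D(\Delta)$.
\end{enumerate}
In the class of spaces with $\kappa=0$ {\rm(}taking $\theta=0${\rm)}, the constant $p^*-1$ in {\rm(2)} and {\rm(4)} is best possible.
\end{thm}

\begin{remark}
The boundedness of $\mathscr R_\alpha$ is proved in \cite[Theorem~1.2]{EXK} for $p\geq2$ when $\kappa^-\in S_K({\bf X})$, and for $p\leq2$ under a constant lower curvature bound. Chen, Jiang, Li and Li \cite{CJLL} removed the curvature assumption for $p\leq2$ by proving weak type $(1,1)$ with constant $2$. For $p>2$, Chen, Duong, Li and Yan \cite{CDLY} obtained boundedness on complete manifolds from an estimate for the heat semigroup. So the point of \eqref{eq:Riesz} and (1) is the constant, which we do not claim to be optimal for these first order transforms. Earlier work on (3) and (4) is discussed in Section~\ref{sec:examples}.
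\end{remark}

Already for $M=\R^2$, assertion (2) answers a well-known question. Let $\BA_{\C}$ be the Fourier multiplier on $L^2(\C;\C)$ with symbol $\bar\xi/\xi$, so that $\BA_{\C}\bar\partial F=\partial F$. Let $\BA_{n,k}:=(\d\d_*-\d_*\d)(-\Delta)^{-1}$ act on $k$-forms on $\R^n$.

\begin{thm}\label{thm:main3}
Let $p\in]1,+\infty[$. Let $Q$ be a homogeneous quadratic polynomial on $\R^n$ whose values are linear maps between two finite-dimensional complex Hilbert spaces. The Fourier multiplier $T_Q$ with symbol $Q(\xi)/|\xi|^2$ satisfies
\begin{equation}\label{eq:mult}
\|T_Q\|_{p,p}\leq(p^*-1)\sup_{|\xi|=1}\|Q(\xi)\|.
\end{equation}
Moreover, for all $n\geq2$ and $1\leq k\leq n-1$,
\[
\|\BA_{\C}\|_{p,p}=\|\BA_{n,k}\|_{p,p}=p^*-1.
\]
\end{thm}

\begin{thm}\label{thm:main4}
Let $W=\Phi_\lambda$ with $\lambda>0$, or $W={\sf B}_p$ with $p\in]1,+\infty[$. Then $W(|\bar\partial F|,|\partial F|)$ is a quasiconcave function of the matrix $DF$. More precisely, for $a,b\in\C$ and $\varphi\in C^\infty(\mathbb T^2;\C)$, where $\mathbb T^2=\R^2/\mathbb Z^2$,
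\[
\int_{\mathbb T^2}W(|a+\bar\partial\varphi|,|b+\partial\varphi|)\,\d x\leq W(|a|,|b|).
\]
\end{thm}

In the next theorem and its proof, $|DF|$ denotes the operator norm.

\begin{thm}\label{thm:main5}
Let $n\geq2$, $k=\lfloor n/2\rfloor$ and $l=n-k$.
\begin{enumerate}
\item[\rm(1)] For $p>l$ and $F\in C_c^\infty(\R^n;\R^n)$,
\begin{equation}\label{eq:Jac}
\left|\int_{\R^n}|DF|^{p-n}\det DF\,\d x\right|\leq\frac{p-k}{p-l}\left|1-\frac np\right|\int_{\R^n}|DF|^p\,\d x.
\end{equation}
\item[\rm(2)] Let $K>1$, let $O\subset\R^n$ be open, and let $F\in W^{1,q}_{\rm loc}(O;\R^n)$ satisfy $|DF|^n\leq K\det DF$ a.e. If $n$ is even and $q>\frac{nK}{K+1}$, then $F\in W^{1,p}_{\rm loc}$ for every $p<n+\frac{n}{K-1}$. If $n$ is odd and $q\geq n$, then $F\in W^{1,p}_{\rm loc}$ for every $p<n+\frac{n-2}{K-1}$.
\end{enumerate}
\end{thm}

\begin{remark}
The lower bound for $\|\BA_\C\|_{p,p}$ is due to Lehto \cite{Le}, and equality was conjectured by Iwaniec \cite{Iw1}. The upper bounds $4(p^*-1)$, $2(p^*-1)$ and $1.575(p^*-1)$ were obtained in \cite{BW}, \cite{NV} and \cite{BJ}. The conjecture for forms is due to Iwaniec and Martin \cite{IM1,IM2}. The bounds in \cite{BL,Hy} for forms of arbitrary degree grow linearly with $n$.

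The function $-\Phi_1$ was studied as a rank-one convex integrand by \v Sver\'ak \cite{Sv}. The case $a=b=0$ of Theorem~\ref{thm:main4} was conjectured in \cite{BW,BM}. Quasiconcavity of ${\sf B}_p$ under restrictions on the distortion is proved in \cite{AIPS,AFGKK}. We know of no earlier proof of these conjectures in full.

For even $n$, \eqref{eq:Jac} is the inequality conjectured by Iwaniec (see \cite{Iw2,IM2}). The map $x|x|^{1/K-1}$ shows that $n+\frac n{K-1}$ is then the optimal exponent, in terms of the outer distortion $K$, in Gehring's higher integrability theorem \cite{Ge}. For $n=2$ this exponent is Astala's theorem \cite{As}. That it would follow in even dimensions from the norm of $\BA_{n,n/2}$ was discovered in \cite{IM1}. For odd $n$ we do not reach the conjectured exponent.
\end{remark}

\begin{remark}
Two ideas are borrowed. The first is to replace the Calder\'on--Zygmund decomposition by an obstacle problem and to use the vanishing of derivatives on the contact set. It is due to Ouyang, Spector and Stockdale \cite{OSS} and was developed further in \cite{CJLL,MWZ,Ou}. The decomposition is a vector-valued form of partial balayage \cite{GS}; see also Brezis and Strauss \cite{BS}. The second is the representation of ${\sf B}_p$ as an integral of the functions $\Phi_\lambda$, due to Baernstein and Montgomery-Smith \cite{BM}. Our contribution is Proposition~\ref{prop:key}, which joins the two. The two branches of $\Phi_\lambda$ correspond to the contact set and its complement, and the resulting error terms cancel.
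\end{remark}

The proofs of Theorems~\ref{thm:main3}--\ref{thm:main5} in Section~\ref{sec:flat} use only Sections~\ref{sec:Burk}--\ref{sec:proof1}.

\section{Burkholder's functions}\label{sec:Burk}
The facts in this section are known \cite{Bu,BM}. We include the short proofs. Set
\[
\Psi_\lambda(x,y):=\Phi_\lambda(x,y)+x^2-y^2=\bigl((\lambda-x)^2-y^2\bigr)\1_{\{x+y>\lambda\}}.
\]

\begin{lem}\label{lem:Phi}
For $x,y,x',y'\geq0$ we have the following.
\begin{enumerate}
\item[\rm(1)] $\Phi_\lambda(x,y)\leq\lambda^2-2\lambda x$. If $x\leq\lambda$, then also $\Phi_\lambda(x,y)\leq y^2-x^2$.
\item[\rm(2)] $|\Phi_\lambda(x,y)-\Phi_\lambda(x',y')|\leq2\lambda\max\{|x-x'|,|y-y'|\}$.
\item[\rm(3)] $\Phi_\lambda(x,y)\geq\lambda^2\1_{\{x+y\geq\lambda\}}-2\lambda x$ and $\Phi_\lambda(x,y)\geq-x^2$.
\item[\rm(4)] The functional $(f,g)\mapsto\int_M\Phi_\lambda(|f|,|g|)\,\d\m$ is finite and continuous on $\MM\times\NN$.
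\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof]
The second branch minus the first equals $(\lambda-x)^2-y^2$. This is non-negative if $x+y\leq\lambda$, and non-positive if $x\leq\lambda\leq x+y$. Hence (1) holds and $\Phi_\lambda$ is continuous. Off the line $x+y=\lambda$ we have
\[
|\partial_x\Phi_\lambda|+|\partial_y\Phi_\lambda|=2\min\{x+y,\lambda\}.
\]
This gives (2), and also (4), since $\Phi_\lambda(0,0)=0$. Finally, (3) is immediate on each branch.
\end{proof}

\begin{lem}\label{lem:Bp}
For $x,y\geq0$,
\begin{align}
\int_0^\infty\lambda^{p-3}\Phi_\lambda(x,y)\,\d\lambda&=\frac{2}{p(2-p)}\,{\sf B}_p(x,y),&&1<p<2,\label{eq:int1}\\
\int_0^\infty\lambda^{p-3}\Psi_\lambda(x,y)\,\d\lambda&=\frac{2}{p(p-1)(p-2)}\,{\sf B}_p(y,x),&&p>2,\label{eq:int2}\\
y^p-(p^*-1)^px^p&\leq p^{2-p}\,{\sf B}_p(x,y),&&1<p<2.\label{eq:major}
\end{align}
\end{lem}
\begin{proof}[\bf Proof]
With $s=x+y$, both integrals equal
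\[
\frac{s^p}{p}-\frac{2xs^{p-1}}{p-1}+\frac{(y-x)s^{p-1}}{2-p}.
\]
Collecting the coefficients of $xs^{p-1}$ and $ys^{p-1}$ gives \eqref{eq:int1} and \eqref{eq:int2}.

For \eqref{eq:major} we may assume $x+y=1$. Put $c:=1/(p-1)>1$ and $\psi(y):=y^p-c^p(1-y)^p$. The right-hand side of \eqref{eq:major} is $p^{2-p}c(py-1)$, which is the tangent line of $\psi$ at $y=1/p$. The function $\psi''$ is decreasing, and it is negative at $1/p$. Thus $\psi$ is first convex and then concave, and the point of tangency lies in the concave part. It is therefore enough to check $y=0$, where the claim reads $p^{2-p}(p-1)^{p-1}\leq1$. This follows from the weighted arithmetic--geometric mean inequality, because $(2-p)p+(p-1)^2=1$.
\end{proof}

\section{Obstacle problem in Hilbert modules}\label{sec:obstacle}
In this section $L$ is a self-adjoint operator on $\MM$ which satisfies (S1) and $L\geq\eps$ for some $\eps>0$. We fix $f\in\MM$ and $\lambda>0$.

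\begin{lem}\label{lem:obstacle}
There exist $\mu\in\MM$ and $v\in D(L)$ with $f=\mu+Lv$ such that, with $\Omega:=\{|v|>0\}$, the following hold.
\begin{enumerate}
\item[\rm(1)] $\|\mu\|_2\leq\|f\|_2$, and $|\mu|\leq\lambda$ $\m$-a.e.
\item[\rm(2)] $\langle v,\mu\rangle=\lambda|v|$ $\m$-a.e. In particular, $|\mu|=\lambda$ $\m$-a.e.\ on $\Omega$, and $\m(\Omega)<\infty$.
\item[\rm(3)] $\displaystyle\lambda\,\m(\Omega)+\int_{M\setminus\Omega}|f-\mu|\,\d\m\leq\int_\Omega|f|\,\d\m$.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof]
The set $\KK:=\{\eta\in\MM\mid|\eta|\leq\lambda\ \m\text{-a.e.}\}$ is closed and convex, and $e^{-tL}\KK\subset\KK$ by (S1). Consider the continuous convex functional
\[
I(\eta):=(L^{-1}(f-\eta),f-\eta).
\]
For $\delta>0$ let $\mu_\delta$ minimize $I(\eta)+\delta\|\eta\|_2^2$ over $\KK$, and put $v_\delta:=L^{-1}(f-\mu_\delta)$. Then
\[
(v_\delta-\delta\mu_\delta,\mu_\delta-\eta)\geq0\qquad\text{for all }\eta\in\KK.
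\]
Taking $\eta=e^{-tL}\mu_\delta$ we get
\[
((1-e^{-tL})v_\delta,\mu_\delta)\geq\delta(\mu_\delta,(1-e^{-tL})\mu_\delta)\geq0.
\]
Divide by $t$ and let $t\to0$. This gives $(f-\mu_\delta,\mu_\delta)\geq0$, hence $\|\mu_\delta\|_2\leq\|f\|_2$.

Let $\mu\in\KK$ be a weak limit point of $\mu_\delta$ as $\delta\to0$. It satisfies (1). Since $I(\mu_\delta)\leq I(\eta)+\delta\|\eta\|_2^2$ for $\eta\in\KK$, and $I$ is weakly lower semicontinuous, $\mu$ minimizes $I$ over $\KK$. Therefore $v:=L^{-1}(f-\mu)\in D(L)$ satisfies
\begin{equation}\label{eq:VI}
(v,\eta)\leq(v,\mu)\qquad\text{for all }\eta\in\KK.
\end{equation}
Take $\eta=\lambda\1_{\{|v|>1/j\}}v/|v|$ and let $j\to\infty$. We obtain $\lambda\|v\|_1\leq(v,\mu)<\infty$. As $\langle v,\mu\rangle\leq\lambda|v|$ a.e., (2) follows.

To prove (3), let $Z_j:=\{|v|=0,\ |Lv|>1/j\}$ and
\[
\eta_j:=\1_\Omega\,\mu-\lambda\1_{Z_j}\frac{Lv}{|Lv|}\in\KK.
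\]
By \eqref{eq:VI}, $(v,e^{-tL}\eta_j)\leq(v,\mu)=(v,\eta_j)$. Hence $((1-e^{-tL})v,\eta_j)\geq0$, and so $(Lv,\eta_j)\geq0$. Since $Lv=f-\mu$, this says that
\[
\lambda\int_{Z_j}|f-\mu|\,\d\m\leq\int_\Omega\langle f-\mu,\mu\rangle\,\d\m\leq\lambda\int_\Omega|f|\,\d\m-\lambda^2\m(\Omega).
\]
Letting $j\to\infty$ proves (3).
\end{proof}

\begin{prop}\label{prop:key}
Let $\mu,v,\Omega$ be as in Lemma~\ref{lem:obstacle}. Suppose that $g,\gamma\in\NN$ satisfy $|g-\gamma|\leq|f-\mu|$ $\m$-a.e.\ on $M\setminus\Omega$. Then
\[
\int_M\Phi_\lambda(|f|,|g|)\,\d\m\leq\|\gamma\|_2^2-\|\mu\|_2^2.
\]
\end{prop}
\begin{proof}[\bf Proof]
On $\Omega$ we use the first inequality of Lemma~\ref{lem:Phi}(1):
\begin{equation}\label{eq:in}
\int_\Omega\Phi_\lambda(|f|,|g|)\,\d\m\leq\lambda^2\m(\Omega)-2\lambda\int_\Omega|f|\,\d\m.
\end{equation}
On $M\setminus\Omega$ we use Lemma~\ref{lem:Phi}(2), and then the second inequality of Lemma~\ref{lem:Phi}(1), which applies because $|\mu|\leq\lambda$:
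\[
\Phi_\lambda(|f|,|g|)\leq\Phi_\lambda(|\mu|,|\gamma|)+2\lambda|f-\mu|\leq|\gamma|^2-|\mu|^2+2\lambda|f-\mu|.
\]
Since $\int_{M\setminus\Omega}|\mu|^2\d\m=\|\mu\|_2^2-\lambda^2\m(\Omega)$, it follows that
\begin{equation}\label{eq:out}
\int_{M\setminus\Omega}\Phi_\lambda(|f|,|g|)\,\d\m\leq\|\gamma\|_2^2-\|\mu\|_2^2+\lambda^2\m(\Omega)+2\lambda\int_{M\setminus\Omega}|f-\mu|\,\d\m.
\end{equation}
The right-hand sides of \eqref{eq:in} and \eqref{eq:out} add up to
\[
\|\gamma\|_2^2-\|\mu\|_2^2+2\lambda\left(\lambda\,\m(\Omega)+\int_{M\setminus\Omega}|f-\mu|\,\d\m-\int_\Omega|f|\,\d\m\right).
\]
The bracket is non-positive by Lemma~\ref{lem:obstacle}(3).
\end{proof}

\section{Proof of Theorem~\ref{thm:main1}}\label{sec:proof1}
\begin{proof}[\bf Proof of Theorem~\ref{thm:main1}]
If $T$ is subordinate to $L$, it is subordinate to $L+\eps$ for every $\eps>0$. By Lemma~\ref{lem:Phi}(4) it is therefore enough to prove \eqref{eq:main} when $L\geq\eps$.

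Apply Lemma~\ref{lem:obstacle} to $f:=Lu$, and put $g:=Tu$ and $\gamma:=T(u-v)$. By (S3),
\[
|g-\gamma|=|Tv|\leq|Lv|=|f-\mu|\qquad\m\text{-a.e.\ on }M\setminus\Omega.
\]
By (S2), $\|\gamma\|_2\leq\|L(u-v)\|_2=\|\mu\|_2$. Proposition~\ref{prop:key} now gives \eqref{eq:main}. The weak type estimate follows from Lemma~\ref{lem:Phi}(3).

For $p=2$, \eqref{eq:mainLp} is (S2). Let $1<p<2$ and $\|Lu\|_p<\infty$. By Lemma~\ref{lem:Phi}(3), the negative part of $\Phi_\lambda(|Lu|,|Tu|)$ is at most $\min\{|Lu|^2,2\lambda|Lu|\}$, which is integrable with respect to $\lambda^{p-3}\d\lambda\,\d\m$. So we may integrate \eqref{eq:main} against $\lambda^{p-3}\d\lambda$ and exchange the integrals. By \eqref{eq:int1},
\[
\int_M{\sf B}_p(|Lu|,|Tu|)\,\d\m\leq0,
\]
and \eqref{eq:major} yields \eqref{eq:mainLp}.
\end{proof}

To reach $p>2$ we use duality. For a bounded operator $R$ between Hilbert modules and $q=p/(p-1)$,
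\begin{equation}\label{eq:dual}
\|R\|_{p,p}\leq\|R^*\|_{q,q}.
\end{equation}
Indeed, pair $Ru$ with $\1_{\{1/j<|Ru|<j\}}|Ru|^{p-2}Ru$, apply H\"older's inequality, and let $j\to\infty$.

\section{Vector calculus for tamed spaces}\label{sec:calculus}
For every strongly local Dirichlet form with carr\'e du champ one has
\begin{equation}\label{eq:dlocal}
|\d f|=0\quad\m\text{-a.e.\ on }\{f=0\},\qquad f\in D(\EE)
\end{equation}
(see \cite[Theorem~I.7.1.1]{BH}). In the rest of this section Assumption~\ref{asmp} and \eqref{eq:theta} are in force. We write $P_t^{\rm HK}:=e^{t\DD}$ and $P_t^\kappa f(x):=\E_x[e^{-A_t^\kappa}f(X_t)]$. The class ${\rm Test}(M)$ consists of the bounded $f\in D(\Delta)$ with $|\d f|$ bounded and $\Delta f\in D(\EE)$.

The following facts are due to Erbar, Rigoni, Sturm and Tamanini \cite{ERST}, Braun \cite{Br} and Kuwae \cite{Ku}. They are collected in \cite[Sections~3--7]{EXK}.

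\begin{lem}\label{lem:calculus}
\begin{enumerate}
\item[\rm(1)] $P_t^{\rm HK}\d f=\d P_tf$ for $f\in D(\EE)$.
\item[\rm(2)] $|P_t^{\rm HK}\omega|\leq P_t^\kappa|\omega|$ $\m$-a.e.\ for $\omega\in L^2(T^*\!M)$.
\item[\rm(3)] If $\omega\in H^{1,2}(T^*\!M)$, then $|\omega|\in D(\EE)$, $|\d|\omega||\leq|\nabla\omega|$ $\m$-a.e., and, for the quasi-continuous version of $|\omega|$,
\[
\|\nabla\omega\|_2^2\leq\|(-\DD)^{\frac12}\omega\|_2^2-\int_M|\omega|^2\d\kappa.
\]
\item[\rm(4)] For $t>0$, $P_t$ maps $L^2\cap L^\infty$ into ${\rm Test}(M)$. Test functions have Hessians in $L^2$. The tensors $\phi\,\d g_1\otimes\d g_2$ with $\phi,g_1,g_2\in{\rm Test}(M)$ span a dense subspace of the $L^2$-tensors. For such functions and $\omega\in H^{1,2}(T^*\!M)$,
\begin{align*}
\int_M\phi\langle\nabla\omega,\d g_1\otimes\d g_2\rangle\,\d\m
&=-\int_M\langle\omega,\d g_2\rangle\bigl(\langle\d\phi,\d g_1\rangle+\phi\Delta g_1\bigr)\d\m\\
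&\qquad-\int_M\phi\,{\rm Hess}\,g_2(\omega,\d g_1)\,\d\m.
\end{align*}
\end{enumerate}
\end{lem}

\subsection{Locality}
\begin{lem}\label{lem:local}
If $\omega\in H^{1,2}(T^*\!M)$, then $\d_*\omega$ and $\nabla\omega$ vanish $\m$-a.e.\ on $\{|\omega|=0\}$.
\end{lem}
\begin{proof}[\bf Proof]
Put $w:=|\omega|\in D(\EE)$. Suppose that $b\in L^1+L^2$ and a $1$-form $\eta$ with $|\eta|\leq Cw$ satisfy
\begin{equation}\label{eq:weakdiv}
\int_M\phi b\,\d\m=(\d\phi,\eta)\qquad\text{for all }\phi\in D(\EE)\cap L^\infty.
\end{equation}
We claim that $b=0$ a.e.\ on $\{w=0\}$. Replace $\phi$ by $\phi\,(1-w/\delta)^+\in D(\EE)\cap L^\infty$. By the Leibniz and chain rules, the right-hand side of \eqref{eq:weakdiv} is then bounded in absolute value by
\[
C\int_{\{0<w\leq\delta\}}\bigl(w|\d\phi|+|\phi||\d w|\bigr)\d\m,
\]
which tends to $0$ with $\delta$. Hence $\int_{\{w=0\}}\phi b\,\d\m=0$. Taking $\phi=P_t\psi$ with $\psi\in L^2\cap L^\infty$ and letting $t\to0$ proves the claim.

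The choice $\eta=\omega$, $b=\d_*\omega$ gives the first assertion. The identity in Lemma~\ref{lem:calculus}(4) extends to $\phi\in D(\EE)\cap L^\infty$ by approximating $\phi$ with $P_t\phi$. It has the form \eqref{eq:weakdiv} with $\eta=-\langle\omega,\d g_2\rangle\d g_1$ and
\[
b=\langle\nabla\omega,\d g_1\otimes\d g_2\rangle+\langle\omega,\d g_2\rangle\Delta g_1+{\rm Hess}\,g_2(\omega,\d g_1).
\]
The last two terms vanish on $\{w=0\}$. So $\1_{\{w=0\}}\nabla\omega$ is orthogonal to a dense set of tensors.
\end{proof}

\subsection{$L^2$-estimates}
Let $\d=J(-\Delta)^{\frac12}$ be the polar decomposition of the closed operator $\d$. Then $JJ^*=\Pi$ and $\d_*=(-\Delta)^{\frac12}J^*$. By Lemma~\ref{lem:calculus}(1), $P_t^{\rm HK}J=JP_t$ on the range of $(-\Delta)^{\frac12}$, and both sides vanish on its kernel. Hence $J$ and $J^*$ intertwine the spectral calculi of $\Delta$ and $\DD$.

\begin{lem}\label{lem:L2}
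\begin{enumerate}
\item[\rm(1)] $\BA_\alpha$ is self-adjoint, and $\mathscr R_\alpha^*=\d_*(\alpha-\DD)^{-\frac12}$. Both are contractions.
\item[\rm(2)] If $\omega\in D(\DD)$, then $\d_*\omega\in D(\EE)$ and $\d\d_*\omega=-\Pi\DD\omega$.
\item[\rm(3)] If $\omega\in H^{1,2}(T^*\!M)$, then $(1-\theta)\|\nabla\omega\|_2^2\leq\|(\alpha-\DD)^{\frac12}\omega\|_2^2$.
\item[\rm(4)] If $f\in D(\Delta)$, then $\d f\in H^{1,2}(T^*\!M)$ and $(1-\theta)\|\nabla\d f\|_2^2\leq\|(\alpha-\Delta)f\|_2^2$.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof]
The projection $\Pi=JJ^*$ commutes with $\DD$, and $\mathscr R_\alpha^*=(-\Delta)^{\frac12}(\alpha-\Delta)^{-\frac12}J^*$. This gives (1). If $\omega\in D(\DD)$, then $J^*\omega\in D(\Delta)$ and $\d\d_*\omega=-J\Delta J^*\omega=-\Pi\DD\omega$, which is (2).

The Stollmann--Voigt inequality (see \cite[(1.1)]{EXK}) states that
\[
\int_Mw^2\d\nu\leq\theta\bigl(\|\d w\|_2^2+(\alpha-\rho)\|w\|_2^2\bigr)
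\]
for quasi-continuous $w\in D(\EE)$. With $w=|\omega|$, Lemma~\ref{lem:calculus}(3) and \eqref{eq:theta} give
\[
\|\nabla\omega\|_2^2\leq\|(-\DD)^{\frac12}\omega\|_2^2+\rho\|\omega\|_2^2+\theta\|\nabla\omega\|_2^2+(\alpha-\rho)\|\omega\|_2^2,
\]
which is (3). Finally, for $f\in D(\Delta)$ the form $\d f=J(-\Delta)^{\frac12}f$ lies in the domain of $(-\DD)^{\frac12}$, and
\[
\|(\alpha-\DD)^{\frac12}\d f\|_2\leq\|(\alpha-\Delta)^{\frac12}(-\Delta)^{\frac12}f\|_2\leq\|(\alpha-\Delta)f\|_2.
\]
So (4) follows from (3).
\end{proof}

\section{Smooth measures of extended Kato class}\label{sec:Kato}
When $\nu\neq0$, the operator $\alpha-\DD$ need not satisfy (S1). We restore this condition by a bounded change of weight.

\begin{lem}\label{lem:gauge}
There is a function $h$ with $1\leq h\leq(1-\theta)^{-1}$ $\m$-a.e.\ such that, for $\omega\in L^2(T^*\!M)$ and $t>0$, the bound $|\omega|\leq h$ implies $|e^{-\alpha t}P_t^{\rm HK}\omega|\leq h$.
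\end{lem}
\begin{proof}[\bf Proof]
Put $\beta:=\alpha-\rho$. Let $\tau$ be an exponential time of rate $\beta$ independent of ${\bf X}$, and set
\[
h(x):=\E_x[e^{A^\nu_\tau}]=\int_0^\infty\beta e^{-\beta s}\E_x[e^{A_s^\nu}]\,\d s\geq1.
\]
We have $\E_x[A_\tau^\nu]=U_\beta\nu(x)\leq\theta$ quasi-everywhere. Khas'minskii's lemma for the process killed at $\tau$ gives $\E_x[(A^\nu_\tau)^j]\leq j!\,\theta^j$, hence $h\leq(1-\theta)^{-1}$. By \eqref{eq:theta} and the Markov property,
\[
e^{-\alpha t}P_t^\kappa h(x)\leq e^{-\beta t}\E_x[e^{A_t^\nu}h(X_t)]\leq\int_t^\infty\beta e^{-\beta s}\E_x[e^{A_s^\nu}]\,\d s\leq h(x).
\]
Now apply Lemma~\ref{lem:calculus}(2).
\end{proof}

\begin{cor}\label{cor:forms}
Let $L=\alpha-\DD$ or $L=(\alpha-\DD)^{\frac12}$, and let $T:D(L)\to\NN$ satisfy {\rm(S2)} and {\rm(S3)}. Then $\|T\omega\|_p\leq C_{p,\theta}\|L\omega\|_p$ for $p\in]1,2]$ and $\omega\in D(L)$.
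\end{cor}
\begin{proof}[\bf Proof]
The closed convex set $\{\omega\mid|\omega|\leq h\}$ is invariant under $e^{-tL}$. For $L=\alpha-\DD$ this is Lemma~\ref{lem:gauge}, and for the square root it follows from Bochner's subordination formula.

Regard $L^2(T^*\!M)$ and $\NN$ as Hilbert modules over $(M,h^2\m)$ with pointwise norms $|\cdot|/h$. The Hilbert norms are unchanged, and now (S1)--(S3) all hold. Theorem~\ref{thm:main1} gives
\[
\int_M|T\omega|^ph^{2-p}\,\d\m\leq(p^*-1)^p\int_M|L\omega|^ph^{2-p}\,\d\m.
\]
The bounds on $h$ complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}
\begin{proof}[\bf Proof of Theorem~\ref{thm:main2}]
The semigroup $e^{-tL}$ with $L=(\alpha-\Delta)^{\frac12}$ is sub-Markovian. By \eqref{eq:dlocal}, $T=\d$ is subordinate to $L$. So \eqref{eq:Riesz} follows from Theorem~\ref{thm:main1}.

(1) The case $p\leq2$ is contained in \eqref{eq:Riesz}. By Lemmas~\ref{lem:local} and \ref{lem:L2}(1), Corollary~\ref{cor:forms} applies to $L=(\alpha-\DD)^{\frac12}$ and $T=\d_*$. Hence $\|\mathscr R_\alpha^*\|_{q,q}\leq C_{q,\theta}$ for $q\in]1,2]$. Since $C_{q,\theta}=C_{p,\theta}$ for conjugate exponents, \eqref{eq:dual} gives the case $p\geq2$.

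(2) Take $L=\alpha-\DD$ and
\[
T\omega:=(2\Pi-1)(-\DD)\omega=2\d\d_*\omega+\DD\omega,
\]
where we used Lemma~\ref{lem:L2}(2). Condition (S2) is clear. On $\{|\omega|=0\}$ we have $\d_*\omega=0$ a.e.\ by Lemma~\ref{lem:local}, and therefore $\d\d_*\omega=0$ a.e.\ by \eqref{eq:dlocal}. Thus $|T\omega|=|\DD\omega|=|L\omega|$ a.e.\ on this set, which is (S3). Corollary~\ref{cor:forms} gives (2) for $p\leq2$. The case $p>2$ follows from self-adjointness and \eqref{eq:dual}.

(3) By Lemmas~\ref{lem:local} and \ref{lem:L2}(3), Corollary~\ref{cor:forms} applies to $L=(\alpha-\DD)^{\frac12}$ and $T=(1-\theta)^{\frac12}\nabla$.

(4) By \eqref{eq:dlocal} and Lemmas~\ref{lem:local} and \ref{lem:L2}(4), $T=(1-\theta)^{\frac12}\nabla\d$ is subordinate to $L=\alpha-\Delta$. Apply Theorem~\ref{thm:main1}.

For optimality take $M=\R^n$. By dilation the best constants do not depend on $\alpha>0$, so we may let $\alpha\to0$. For (2), the assertion is then the lower bound for $\BA_{2,1}$ proved in the next section.

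For (4), let $\chi_R$ be a smooth radial cut-off function which equals $1$ on $\{1\leq|x|\leq R\}$, vanishes outside $\{\frac12<|x|<2R\}$, and satisfies $|\nabla^j\chi_R|\leq C|x|^{-j}$ for $j=1,2$. Let $n>2p$ and $f_R:=\chi_R|x|^{2-n/p}$. In the integrals of $|\nabla\d f_R|^p$ and $|\Delta f_R|^p$, the two transition regions contribute $O(1)$ and the middle region contributes a multiple of $\log R$. Therefore
\[
\lim_{R\to\infty}\frac{\|\nabla\d f_R\|_p}{\|\Delta f_R\|_p}=\frac{\sqrt{(1-n/p)^2+n-1}}{n(1-1/p)}.
\]
The right-hand side tends to $1/(p-1)=p^*-1$ as $n\to\infty$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main3}, \ref{thm:main4} and \ref{thm:main5}}\label{sec:flat}
The gradient of a function in $W^{1,2}_{\rm loc}$ vanishes a.e.\ on its zero set. Applying this twice, we see that
\begin{equation}\label{eq:W22}
\partial_i\partial_jv=0\quad\text{a.e.\ on }\{v=0\},\qquad v\in W^{2,2}_{\rm loc}.
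\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main3}]
Normalize so that $\|Q(\xi)\|\leq|\xi|^2$. Let $L=\eps-\Delta$ act componentwise, with domain $W^{2,2}$, and let $T=Q(-i\nabla)$. Condition (S1) holds because the heat kernel is a probability density. Condition (S2) holds by Plancherel's theorem, and (S3) by \eqref{eq:W22}.

For $f\in L^2$ we apply Theorem~\ref{thm:main1} to $u=(\eps-\Delta)^{-1}f$. As $\eps\to0$, $Tu\to T_Qf$ in $L^2$. By Lemma~\ref{lem:Phi}(4),
\begin{equation}\label{eq:PhiQ}
\int_{\R^n}\Phi_\lambda(|f|,|T_Qf|)\,\d x\leq0,
\end{equation}
and by Fatou's lemma \eqref{eq:mult} holds for $p\leq2$. The adjoint of $T_Q$ is $T_{Q^*}$, which is of the same form. So \eqref{eq:mult} holds for all $p$.

The symbol of $\BA_\C$ is $\bar\xi^2/|\xi|^2$. The symbol of $\BA_{n,k}$ is the orthogonal reflection
\[
\omega\mapsto2|\xi|^{-2}\,\xi\wedge\iota_\xi\omega-\omega.
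\]
Hence both operators have norm at most $p^*-1$.

The lower bounds are classical \cite{Le,IM2}, and we recall the argument. With $\chi_R$ as above, the function $F_R(z):=\chi_R(z)z|z|^{-2/p}$ satisfies
\[
|\partial F_R|=(p-1)|\bar\partial F_R|=(1-1/p)|z|^{-2/p}\qquad\text{for }1<|z|<R.
\]
Testing with $F_R$ and $\bar F_R$ and letting $R\to\infty$ gives $\|\BA_\C\|_{p,p}\geq p^*-1$. If the real form $a\,\d x_1+b\,\d x_2$ is identified with $f=a+ib$, then $\BA_{2,1}f=\overline{\BA_\C f}$. So the same lower bound holds for $\BA_{2,1}$.

In general, write $x=(x',x'')\in\R^2\times\R^{n-2}$ and apply $\BA_{n,k}$ to
\[
\phi(x''/R)\,\eta(x')\wedge\d x_3\wedge\dots\wedge\d x_{k+1},
\]
where $\eta$ is a test $1$-form and $\phi$ is a test function. After rescaling $x''$, the image converges in $L^2$ to $\phi\,(\BA_{2,1}\eta)\wedge\d x_3\wedge\dots\wedge\d x_{k+1}$ as $R\to\infty$. Fatou's lemma gives $\|\BA_{n,k}\|_{p,p}\geq\|\BA_{2,1}\|_{p,p}$.
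\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main4}]
Put $f:=a+\bar\partial\varphi$ and $g:=b+\partial\varphi$. By Parseval's identity,
\begin{equation}\label{eq:null}
\|b+\partial\psi\|_2^2-\|a+\bar\partial\psi\|_2^2=|b|^2-|a|^2\qquad\text{for all }\psi\in W^{1,2}(\mathbb T^2;\C).
\end{equation}
We first treat $W=\Phi_\lambda$. If $|a|+|b|\geq\lambda$, then Lemma~\ref{lem:Phi}(1) gives
\[
\int_{\mathbb T^2}\Phi_\lambda(|f|,|g|)\,\d x\leq\lambda^2-2\lambda\|f\|_1\leq\lambda^2-2\lambda|a|=\Phi_\lambda(|a|,|b|).
\]

Suppose that $|a|+|b|<\lambda$. Lemma~\ref{lem:obstacle}, with $L=\eps-\Delta$ on $L^2(\mathbb T^2;\C)$, gives $f=\mu+\eps v-\Delta v$. Pairing with $v$ and integrating by parts, we find
\[
\lambda\|v\|_1+\eps\|v\|_2^2+\|\nabla v\|_2^2=(f,v)\leq|a|\|v\|_1+\|\varphi\|_2\|\nabla v\|_2.
\]
Since $|a|<\lambda$, this implies $\|\eps v\|_2^2\leq\eps\|\varphi\|_2^2$.

Let $\psi:=\varphi+4\partial v$ and $\gamma:=b+\partial\psi$. Then $a+\bar\partial\psi=f+\Delta v=\mu+\eps v$, and $\gamma=g$ a.e.\ on $\{v=0\}$ by \eqref{eq:W22}. Proposition~\ref{prop:key} and \eqref{eq:null} yield
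\[
\int_{\mathbb T^2}\Phi_\lambda(|f|,|g|)\,\d x\leq|b|^2-|a|^2+\|\mu+\eps v\|_2^2-\|\mu\|_2^2.
\]
As $\|\mu\|_2\leq\|f\|_2$, the right-hand side tends to $|b|^2-|a|^2=\Phi_\lambda(|a|,|b|)$ when $\eps\to0$.

For $1<p<2$, the assertion for ${\sf B}_p$ now follows from \eqref{eq:int1}. For $p=2$ it is \eqref{eq:null}. By \eqref{eq:null} the assertion also holds for $W=\Psi_\lambda$. Hence, by \eqref{eq:int2}, it holds for $W(x,y)={\sf B}_p(y,x)$ when $p>2$. Replacing $(a,b,\varphi)$ by $(\bar b,\bar a,\bar\varphi)$ exchanges the two variables, which finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main5}]
(1) Following \cite{IM1}, we pull back constant forms. Fix $\lambda>0$ and put $G:=F/\lambda$. Define two fields of endomorphisms of $\Lambda^k\R^n$ by
\[
E\omega:=G^*\omega,\qquad B\omega:=\star^{-1}G^*(\star\omega),
\]
where $\star$ is the Hodge star. For a constant form $\omega$, the form $E\omega$ is closed and $B\omega$ is coclosed, and both have compact support. Hence $f:=(E+B)/2$ and $g:=(E-B)/2$ satisfy $g=\BA_{n,k}f$, column by column. We use the Hilbert--Schmidt norm on endomorphisms, normalized so that the identity has norm $1$. Then \eqref{eq:PhiQ} applies and $\|f\|_2=\|g\|_2$, so that
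\begin{equation}\label{eq:Psi1}
\int_{\R^n}\Psi_1(|f|,|g|)\,\d x\leq0.
\end{equation}

Consider a point at which $DF\neq0$, and put
\[
t:=\frac{|DF|}\lambda,\qquad j:=\frac{\det DF}{|DF|^n},\qquad d:=jt^n,\qquad r:=\max\{t^k,t^l\},\qquad s:=|f|+|g|.
\]
Rotations commute with $\star$. So, in computing norms, we may assume that $DG$ is diagonal with real entries $\sigma_i$, $|\sigma_i|\leq t$. Then $E$ and $B$ are diagonal, with entries $e_I=\prod_{i\in I}\sigma_i$ and $b_I=\prod_{i\notin I}\sigma_i$, where $\#I=k$. We have $e_Ib_I=d$ and $(r^2-e_I^2)(r^2-b_I^2)\geq0$. Averaging over $I$ gives
\[
|f|^2-|g|^2=d,\qquad 2(|f|^2+|g|^2)\leq r^2+d^2/r^2.
\]
If $s>0$, then $2(|f|^2+|g|^2)=s^2+d^2/s^2$. Both $s^2$ and $r^2$ are at least $|d|$, and $\tau\mapsto\tau+d^2/\tau$ is strictly increasing on that range. Therefore $s\leq r$.

For $s>0$ we also have $2|f|=s+d/s$, and hence
\[
\Psi_1(|f|,|g|)=(s-1)^+\,(d/s-1).
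\]
For fixed $d$ this is non-increasing in $s\geq\sqrt{|d|}$. Replacing $s$ by $r$, we obtain
\[
\Psi_1(|f|,|g|)\geq V(t,j):=(t^l-1)^+(jt^k-1).
\]
This also holds if $s=0$, since then $j=0$. Where $DF=0$ we put $t=j=0$. By \eqref{eq:Psi1} and $\int\det DF\,\d x=0$, we conclude that for every $\lambda>0$,
\begin{equation}\label{eq:V}
\int_{\R^n}V(t,j)\,\d x=\int_{\R^n}\bigl(V(t,j)-jt^n\bigr)\d x\leq0.
\end{equation}

Integrate \eqref{eq:V} against $\lambda^{p-1}\d\lambda$, using the first integrand if $p>n$ and the second if $l<p<n$. In both cases the double integral converges absolutely, and the integral in $\lambda$ equals
\[
|DF|^p\left(\frac j{p-n}-\frac j{p-k}-\frac1{p-l}+\frac1p\right)
=l\,|DF|^p\left(\frac{j}{(p-n)(p-k)}-\frac1{p(p-l)}\right).
\]
This proves \eqref{eq:Jac} for one sign. Composing $F$ with a reflection gives the other. For $p=n$ both sides vanish.

(2) We use the standard continuity argument (cf.\ \cite{IM2}). Let $c(p)$ be the constant in \eqref{eq:Jac}, and let $I_K$ be the component of $\{p>l\mid c(p)<1/K\}$ which contains $n$. If $n$ is even, then $I_K=]\frac{nK}{K+1},\frac{nK}{K-1}[$. If $n$ is odd and $p\geq n$, then $(p-k)(p-2)\leq p(p-l)$, so $c(p)\leq\frac{p-n}{p-2}$. Hence $I_K\supset[n,n+\frac{n-2}{K-1}[$ in that case. It suffices to show that if $F\in W^{1,p}_{\rm loc}$ for one $p\in I_K$, then this holds for all $p\in I_K$.

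Suppose that $p\in I_K$ and $F\in W^{1,p}_{\rm loc}$. The function $H(X):=|X|^{p-n}\det X-c(p)|X|^p$ satisfies
\[
|H(X+Y)-H(X)|\leq C(|X|+|Y|)^{p-1}|Y|.
\]
So \eqref{eq:Jac} extends to compactly supported maps in $W^{1,p}$. Apply it to $\eta(F-z)$, where $0\leq\eta\in C_c^\infty(O)$ and $z\in\R^n$. Since $H(\eta DF)\geq(1/K-c(p))|\eta DF|^p$, Young's inequality gives
\begin{equation}\label{eq:Cacc}
\|\eta DF\|_p\leq C\,\||F-z|\,|\nabla\eta|\|_p,
\end{equation}
where $C$ is bounded for $p$ in compact subsets of $I_K$.

By the Sobolev--Poincar\'e inequality, \eqref{eq:Cacc} yields a weak reverse H\"older inequality for $|DF|$ on balls. Gehring's lemma then shows that $F\in W^{1,p+\delta}_{\rm loc}$ for some $\delta>0$. On the other hand, suppose that $p_0\in I_K$ and $F\in W^{1,p}_{\rm loc}$ for all $p<p_0$. Then $F\in L^{p_0}_{\rm loc}$ by Sobolev embedding, and letting $p\uparrow p_0$ in \eqref{eq:Cacc} gives $F\in W^{1,p_0}_{\rm loc}$. Thus $\{p\in I_K\mid F\in W^{1,p}_{\rm loc}\}$ is both open and closed in $I_K$.
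\end{proof}

\section{Examples}\label{sec:examples}
An abstract Wiener space with its Ornstein--Uhlenbeck form is tamed by $\kappa=\m$. Theorem~\ref{thm:main2} applies with $\rho=\theta=0$, and we may let $\alpha\to0$. This gives Meyer's inequality
\[
\|\d f\|_p\leq(p^*-1)\|(-\Delta)^{\frac12}f\|_p,\qquad p\in]1,+\infty[.
\]
The martingale proof of Arcozzi \cite{Ar} gives the constant $2(p^*-1)$. For $p\leq2$ we also get $\|\nabla\d f\|_p\leq(p^*-1)\|\Delta f\|_p$.

\bigskip

Next consider a complete weighted Riemannian manifold whose Bakry--\'Emery tensor is at least $-\rho$. The boundedness of $\mathscr R_\alpha$ is Bakry's theorem \cite{Ba}, and Carbonaro and Dragi\v cevi\'c \cite{CD} obtained the constant $12(p^*-1)$. Theorem~\ref{thm:main2}(1) gives $p^*-1$. Covariant Riesz transforms were estimated in \cite{BDG,HW} under bounds on the full curvature tensor. Theorem~\ref{thm:main2}(3) shows that, for $1$-forms and $p\leq2$, the lower Ricci bound is enough. The Calder\'on--Zygmund inequality for $p\leq2$ under a lower Ricci bound is due to Cao, Cheng and Thalmaier \cite{CCT}. Theorem~\ref{thm:main2}(4) gives its best dimension-free constant.

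\bigskip

We finish with further cases covered by our results.

\begin{example}[RCD spaces]
An ${\sf RCD}(-\rho,\infty)$-space with $\rho\geq0$ is tamed by $-\rho\m$. Hence all four estimates of Theorem~\ref{thm:main2} hold with the constant $p^*-1$ for $\alpha>\rho$.
\end{example}

\begin{example}[Riemannian manifolds with boundary]
Let $M$ be a compact manifold with smooth boundary, with volume measure $\mathfrak v$ and surface measure $\mathfrak s$. Let $k$ and $\ell$ be continuous lower bounds for the Ricci tensor and the second fundamental form. The Neumann form is tamed by $\kappa=k\mathfrak v+\ell\mathfrak s$, and $|\kappa|\in S_K({\bf X})$ (see \cite{ERST}). Therefore
\[
\limsup_{\alpha\to\infty}\|\BA_\alpha\|_{p,p}\leq p^*-1,
\]
whether or not the boundary is convex. If $k,\ell\geq0$, the bound $p^*-1$ holds for every $\alpha>0$.
\end{example}

\begin{example}[Forms of higher degree]
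Let $M$ be a complete Riemannian manifold whose Weitzenb\"ock curvature on $k$-forms is at least $-\rho$, and let $\alpha>\rho\geq0$. Put $L=\alpha+\d\d_*+\d_*\d$ and $T=\d\d_*-\d_*\d$. Condition (S1) is the semigroup domination of \cite{HSU}. Condition (S2) holds on compactly supported smooth forms, and these form a core for $L$. Condition (S3) follows from elliptic regularity and \eqref{eq:W22}. Since $TL^{-1}$ is self-adjoint, Theorem~\ref{thm:main1} and \eqref{eq:dual} give
\[
\|TL^{-1}\|_{p,p}\leq p^*-1,\qquad p\in]1,+\infty[,
\]
in every dimension and degree.
\end{example}

\begin{example}[Korn's inequality]
Let $u\in C_c^\infty(\R^n;\R^n)$, and let $e$ and $w$ be the symmetric and antisymmetric parts of $Du$. With $P=\xi\otimes\xi/|\xi|^2$ one has $\hat w=\hat eP-P\hat e$. The map $Y\mapsto YP-PY$ is a contraction for the Hilbert--Schmidt norm. By \eqref{eq:mult}, $\|w\|_p\leq(p^*-1)\|e\|_p$ for all $n$ and all $p\in]1,+\infty[$.
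\end{example}

\end{document}
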